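\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{ques}[thm]{Question}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{fact}[thm]{Fact}
\numberwithin{equation}{section}

\newcommand{\D}{\mathsf{D}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\tO}{\widetilde{O}}
\newcommand{\ATIME}{\mathsf{ATIME}}
\DeclareMathOperator{\polylog}{polylog}
\DeclareMathOperator{\lev}{lev}

\begin{document}
\title{Sublinear Depth for Unrestricted Sequential Composition and Random-Access Machines via Recycled Guesses}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The program of Karchmer, Raz and Wigderson seeks depth lower bounds by showing that depth accumulates under composition. In the tight theorems known for an outer universal relation, each intermediate bit costs one unit of depth. We ask whether this remains true for the most general kind of composition, where $s$ Boolean functions are applied one after another and each may read the input and all earlier outputs.

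We show that it fails by a polynomial factor, for every choice of functions of moderate depth. If each function has depth at most $d\le s/\log^2 s$, then the composition has depth $O(s^{3/4}(d+\log s)^{1/4})$. No assumption is made on the wiring, so the theorem applies to circuits with $s$ threshold gates of unbounded fan-in and to computations with data-dependent memory access. In particular, a word RAM running in time $t$ can be simulated by an alternating Turing machine in time $t^{3/4}\polylog t$. It follows unconditionally that quantified Boolean formulas of length $n$ cannot be evaluated in time $O(n^{4/3-\epsilon})$ on a word RAM, however much memory is used.

The proof rests on one identity over a finite field. Once a guessed block of the computation can be recomputed, the identity turns the bits that held this guess into a guess for a later block.
\end{abstract}

\newpage
\tableofcontents
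\newpage

\section{Introduction}
The $\mathbf{P}$ versus $\mathbf{NC^1}$ problem asks whether some efficient computations are inherently sequential. Write $\D(f)$ for the least depth of a fan-in two De Morgan formula for $f$. By the theorem of Karchmer and Wigderson \cite{KW90}, this is also the communication complexity of the relation $\mathrm{KW}_f$, in which two players hold a $1$-input and a $0$-input of $f$ and look for a coordinate where they differ. The best lower bound for an explicit function is still $(3-o(1))\log n$ \cite{Has98}.

Karchmer, Raz and Wigderson \cite{KRW95} proposed to build deep functions by composition. Their conjecture says that the block composition $f\diamond g$, which applies $f$ to the values of $g$ on $m$ disjoint inputs, has depth close to $\D(f)+\D(g)$. It is well understood when $f$ is replaced by the universal relation $\mathrm{U}_m$. Improving on Mihajlin and Smal \cite{MS21}, Wu \cite{Wu23} proved a lower bound of $m+n-O(\sqrt m)$ for $\mathrm{U}_m\diamond\mathrm{KW}_g$, for most $n$-bit functions $g$ and a wide range of $m$. Chukhin, Kulikov, Mihajlin and Smal \cite{CKMS26} reduced the loss to $O(\log n)$ for $m\le n^2$. In these theorems the players must pay for essentially every one of the $m$ intermediate bits. For actual outer functions the picture is mixed. Meir \cite{Meir23} proved a lower bound for a stronger notion of composition, while Karchmer and Karchmer \cite{KK26} found functions with $\D(F\diamond F)=(3/2+o(1))\D(F)$.

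Block composition uses each intermediate value in just one outer function. A general computation may use a value again at any later time, which leads to the following notion.

\begin{defn}[Sequential composition]\label{def:seq}
For $c=1,\dots,s$, let $f_c:\{0,1\}^{n+c-1}\to\{0,1\}$. On input $X\in\{0,1\}^n$, put $z_c=f_c(X,z_1,\dots,z_{c-1})$. The \emph{sequential composition} of $f_1,\dots,f_s$ is the function $F(X)=z_s$.
\end{defn}

Suppose that $\D(f_c)\le d$ for all $c$. Substitution gives $\D(F)\le sd$. Guessing all the $z_c$ and checking them in parallel gives $\D(F)\le s+d+\lceil\log s\rceil$, which pays one unit per intermediate bit. The lower bounds above suggest asking whether this price can be forced.

\begin{ques}\label{q:main}
Are there $s$ functions of depth $s^{o(1)}$ whose sequential composition has depth $s^{1-o(1)}$? In particular, are there random-access computations of $t$ steps that need depth $t^{1-o(1)}$?
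\end{ques}

We answer both parts in the negative.

\subsection{Our results}
Our first result is a composition theorem that holds for arbitrary functions.

\begin{thm}\label{thm:comp}
Let $s\ge2$ and $d\le s/\log^2 s$. If $F$ is the sequential composition of $s$ functions of depth at most $d$, then
\[
\D(F)=O\big(s^{3/4}(d+\log s)^{1/4}\big).
\]
\end{thm}

The bound counts the bits that are produced, regardless of how often they are read. For example, $s$ threshold gates joined by $\Theta(s^2)$ wires can be simulated in fan-in two depth $O(s^{3/4}\log^{1/4}s)$; see Corollary~\ref{cor:gates}. A memory read is also a shallow function of the whole history. Since our construction is uniform, we obtain the following theorem, where $\tO$ hides polylogarithmic factors. The machine model is described in Section~\ref{s:ram}.

\begin{thm}\label{thm:ram}
Every language decided by a word RAM in time $t(n)\ge n$ is decided by an alternating Turing machine in time $\tO(t^{3/4})$. It also has formulas of depth $\tO(t^{3/4})$.
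\end{thm}

A speedup of this kind yields a lower bound for a natural problem.

\begin{thm}\label{thm:qbf}
For every $\epsilon>0$, no word RAM with $O(\log n)$-bit words decides the truth of quantified Boolean formulas of length $n$ in time $O(n^{4/3-\epsilon})$.
\end{thm}

These results neither prove nor refute the KRW conjecture for block composition, and they give no new depth lower bound. Section~\ref{s:disc} explains why.

\paragraph{Comparison with related works.}
Paterson and Valiant \cite{PV76} showed that fan-in two circuits of size $s$ have depth $O(s/\log s)$. Dymond and Tompa \cite{DT85} simulated $t$ steps of a multitape Turing machine in alternating time $O(t/\log t)$. Both arguments save a logarithmic factor and use the sparsity of the computation graph. In Definition~\ref{def:seq} that graph may be complete.

Williams \cite{Wil25}, using the tree evaluation algorithm of Cook and Mertz \cite{CM24}, simulated multitape time $t$ in \emph{space} $O(\sqrt{t\log t})$. The general conversion from space to depth squares the bound, so it gives no saving in depth here. Williams also remarks that the large in-degree of the computation graph prevents his method from handling random access, for which the classical space simulations save a logarithmic factor \cite{PR81,HLMW86}. Alternating time is contained in deterministic space \cite{CKS81}, so Theorem~\ref{thm:ram} also saves a polynomial factor in space for RAMs.

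Mak \cite{Mak97} simulated RAM time $t$ in $O(\sqrt t\log t)$ steps of a PRAM with an unrestricted number of processors. One step of such a machine may require large depth, so this does not answer Question~\ref{q:main}. We know of no earlier bound of the form $n^{1+\epsilon}$ for quantified Boolean formulas on RAMs with unrestricted memory.

\paragraph{Our approach.}
Cut the computation into $r$ blocks $x_1,\dots,x_r$ of $b$ bits each, as in \cite{HPV77,Wil25}. Each block is a low-degree polynomial in the earlier blocks, and this polynomial has depth $O(b)$. With guesses for $h$ consecutive blocks, we could recompute all $h$ of them in parallel. We would like to pay for $h$ guesses once and use the same bits in all $r/h$ rounds.

So let the guess for $x_c$ carry the guess for $x_{c+h}$ inside it. Schematically,
\[
\rho_c=x_c+\tau_c\,\rho_{c+h},
\]
where $\tau_c$ is a nonzero field element. Once $x_c$ has been recomputed, we subtract it and divide by $\tau_c$, and this releases $\rho_{c+h}$. The difficulty is that later blocks have meanwhile been given $\rho_c$ in place of $x_c$. However, the resulting error in the final answer is a polynomial in $\tau_c$ without constant term. If its degree is small enough, it disappears when we sum over all nonzero $\tau_c$.

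Two points make this affordable. First, the new computation has only $r/h$ rounds, so the degree is about $2^{r/h}$ and each $\tau_c$ needs only about $r/h$ bits. Second, the guesses must not grow as they are nested. We achieve this by viewing a guess as a vector of field elements when we bound the degree in $\tau_c$, and as a vector of bits when we release the next guess. Up to logarithmic factors, the depth is
\begin{equation}\label{eq:costs}
\underbrace{hb}_{\text{guesses}}\;+\;\underbrace{(r/h)\,b}_{\text{rounds}}\;+\;\underbrace{r\cdot(r/h)}_{\text{the elements }\tau_c}.
\end{equation}
For $b=r=\sqrt s$ and $h=s^{1/4}$, each term is $s^{3/4}$.

Several ingredients are borrowed. Adding a value to a register that already holds other data is the idea of catalytic computation \cite{BCKLS14}. Removing the other data by summing a low-degree polynomial over roots of unity is the method of Cook and Mertz \cite{CM24}, which is related to interpolation along a line \cite{BF90}. Folkertsma and Speelman \cite{FS26} use catalysts to move a block of a quantum circuit back in time. Our contribution is the identity of Theorem~\ref{thm:identity}, in which the other data are the guesses for the future, and which is indifferent to the wiring.

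\subsection{Organization of the rest of the paper}
Section~\ref{s:prelim} fixes the models and collects standard facts. Section~\ref{s:core} proves the identity and a depth bound for steps of low degree. Section~\ref{s:comp} derives Theorem~\ref{thm:comp}. Section~\ref{s:sim} makes the construction uniform and proves Theorems~\ref{thm:ram} and~\ref{thm:qbf}. Section~\ref{s:disc} discusses what remains open.

\section{Preliminaries and Notations}\label{s:prelim}
We write $[k]=\{1,\dots,k\}$ and take logarithms to base two. We identify $\{0,1\}$ with $\F_2$, which is a subfield of every field used below.

\subsection{Boolean and arithmetic formulas}
A De Morgan formula has binary $\wedge$ and $\vee$ gates, with literals or constants at the leaves. In our constructions we also use binary $\oplus$ gates. Eliminating them at most doubles the depth.

\begin{defn}
An \emph{$(\alpha,\mu)$-formula} is an arithmetic formula over $\F_2$ with binary $+$ and $\times$ gates, in which every path from the root to a leaf has at most $\alpha$ gates and at most $\mu$ multiplication gates. It \emph{represents} a Boolean function if the two agree on all Boolean inputs.
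\end{defn}

\begin{fact}\label{f:arith}
\begin{enumerate}
\item The polynomial computed by an $(\alpha,\mu)$-formula has degree at most $2^\mu$.
\item A Boolean function of depth $d$ is represented by a $(3d+1,d)$-formula.
\item Let $e\ge2$ and write the elements of $\F_{2^e}$ in a fixed basis over $\F_2$. When an $(\alpha,\mu)$-formula is evaluated over $\F_{2^e}$, each bit of its value is a function of depth $O(\alpha+\mu\log e)$ of the bits of its arguments.
\end{enumerate}
\end{fact}
\begin{proof}
The first item follows by induction. For the second, replace $\neg z$ by $1+z$, replace $z\wedge z'$ by $zz'$, and replace $z\vee z'$ by $1+(1+z)(1+z')$. For the third, addition is bitwise, and the $k$-th bit of a product $zz'$ is $\bigoplus_{i,j\in[e]}(\gamma_{ijk}\wedge z_i\wedge z'_j)$, where the $\gamma_{ijk}$ are the structure constants of the basis.
\end{proof}

\begin{fact}\label{f:sum}
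Let $\K$ be a field of characteristic two with $q$ elements. If $P\in\K[\tau]$ has degree less than $q-1$, then $\sum_{\tau\in\K^*}P(\tau)=P(0)$.
\end{fact}
\begin{proof}
The group $\K^*$ is cyclic of order $q-1$. Hence $\sum_{\tau\in\K^*}\tau^k=0$ for $0<k<q-1$. For $k=0$ the sum is $q-1$, which equals $1$ in $\K$.
\end{proof}

\subsection{Compositions of blocks}
\begin{defn}
An \emph{$(r,b)$-system} is a sequence of maps $U_c:\{0,1\}^n\times(\{0,1\}^b)^{c-1}\to\{0,1\}^b$ for $c\in[r]$. Its \emph{trace} on input $X$ is the sequence $x_1,\dots,x_r$ given by
\[
x_c=U_c(X,x_1,\dots,x_{c-1}).
\]
The system has \emph{type $(\alpha,\mu)$} if every coordinate of every $U_c$ is represented by an $(\alpha,\mu)$-formula. In that case we fix such formulas and use them to evaluate $U_c$ over any extension of $\F_2$.
\end{defn}

\subsection{Random-access machines and alternation}\label{s:ram}
A \emph{word RAM} has a finite deterministic program, a constant number of $w$-bit registers, and $2^w$ memory words that are initially zero. In one step it can load or store a word at the address held in a register, read an input bit at the index held in a register, branch, or apply an operation to its registers. We allow any fixed set of operations computable in time polynomial in $w$. For running time $t=t(n)\ge n$, we assume that $\log n\le w\le\polylog t$, and that $t$ and $w$ can be computed from the binary expansion of $n$ in time $\polylog t$.

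Our alternating Turing machines read their input through an index tape, as is usual for sublinear time bounds. We write $\ATIME[T]$ for the languages they decide in time $O(T)$. For $T\ge n$ the index tape makes no difference, since an input bit can be guessed and then checked on a separate universal branch. We use three standard results.

\begin{fact}[\cite{CKS81}]\label{f:cks}
A predicate on $O(S)$-bit inputs that is decidable in deterministic space $O(S)$ is decidable in alternating time $O(S^2)$.
\end{fact}

\begin{fact}[Alternating time hierarchy, see \cite{PPR80}]\label{f:hier}
For every $0<\gamma<1$, we have $\ATIME[n^2]\not\subseteq\ATIME[n^{2-\gamma}]$.
\end{fact}

\begin{fact}[\cite{Sch78,PF79}]\label{f:cook}
Let $V$ be a deterministic multitape Turing machine running in linear time. Given $N$, one can construct in time $\tO(N)$ a CNF $\varphi(y,z)$ such that $V$ accepts $y\in\{0,1\}^N$ if and only if $\exists z\,\varphi(y,z)$.
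\end{fact}

\section{A Composition Theorem for Steps of Low Degree}\label{s:core}
The argument has two lemmas. The packing lemma stores a block in field elements so that it can be read by a map that is linear in the bits and has low degree over the field. The recycling lemma exchanges one guess for another. Applying it once per block gives the identity, from which we read off the depth bound.

Let $a\ge2$ and $v\ge1$ be integers. Put $B=av$ and $m=2B$, and let $\K$ be the field with $2^{2a}$ elements. Fix a basis of $\K$ over $\F_2$ whose first element is $1$. This identifies $\K^v$ with $\F_2^m$. For $\tau\in\K^*$, let $M_\tau\in\F_2^{m\times m}$ be the invertible matrix of multiplication by $\tau$ on $\K^v$.

\begin{lem}[The packing lemma]\label{lem:pack}
There are matrices $E\in\F_2^{m\times B}$ and $W\in\K^{B\times m}$ with the following properties.
\begin{enumerate}
\item $WE$ is the identity matrix.
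\item For every $u\in\F_2^m$, each coordinate of $WM_\tau u$ is given by a polynomial in $\tau$ of degree at most $2^{a-1}$ with zero constant term.
\end{enumerate}
\end{lem}
\begin{proof}
It suffices to treat $v=1$ and then take block-diagonal matrices. Let $\mathbb L\subseteq\K$ be the subfield with $2^a$ elements, and put
\[
T(z)=z+z^2+z^4+\dots+z^{2^{a-1}}.
\]
The map $T:\K\to\K$ is $\F_2$-linear, and its restriction to $\mathbb L$ is the trace from $\mathbb L$ to $\F_2$. Let $\theta$ generate $\mathbb L^*$. The elements $\beta_i=\theta^{i-1}$ for $i\in[a]$ form a basis of $\mathbb L$. The trace form is nondegenerate, so there are unique $\xi_1,\dots,\xi_a\in\mathbb L$ such that $T(\beta_i\xi_k)$ is $1$ for $i=k$ and $0$ otherwise.

Let $E$ be the matrix of the map $x\mapsto\sum_k x_k\xi_k$. Let $W$ be the matrix that takes the bit vector of $z\in\K$ to $(T(\beta_iz))_{i\in[a]}$; it exists because this map is $\F_2$-linear. The first property follows from the choice of the $\xi_k$. For the second, if $u$ is the bit vector of $z$, then the $i$-th coordinate of $WM_\tau u$ is
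\[
T(\beta_i\tau z)=\sum_{k=0}^{a-1}(\beta_iz)^{2^k}\tau^{2^k}.\qedhere
\]
\end{proof}

\begin{lem}[The recycling lemma]\label{lem:recycle}
Let $G:\K^B\times\F_2^m\to\K$. Suppose that for every $u$, the function $G(\cdot,u)$ is given by a polynomial of degree at most $2^a$. Then for every $x\in\F_2^B$,
\begin{equation}\label{eq:recycle}
\sum_{u\in\F_2^m}G(x,u)=\sum_{\tau\in\K^*}\ \sum_{\rho\in\F_2^m}G\big(W\rho,\;M_\tau^{-1}(\rho+Ex)\big).
\end{equation}
\end{lem}
\begin{proof}
For fixed $\tau$, the substitution $\rho=Ex+M_\tau u$ is a bijection of $\F_2^m$. Since $WEx=x$, the right side of \eqref{eq:recycle} equals
\[
\sum_{u\in\F_2^m}\ \sum_{\tau\in\K^*}G(x+WM_\tau u,\;u).
\]
Fix $u$. By Lemma~\ref{lem:pack}, the summand is a polynomial in $\tau$ with constant term $G(x,u)$ and degree at most $2^a\cdot2^{a-1}<2^{2a}-1$. By Fact~\ref{f:sum}, the inner sum is $G(x,u)$.
\end{proof}

On the left of \eqref{eq:recycle}, the first argument of $G$ depends on $x$ and the second is guessed. On the right, the first argument is guessed and only the second depends on $x$. This saves depth when the second argument is needed much later than the first.

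Now consider an $(r,B)$-system of type $(\alpha,\mu)$ with $r=h^2$, and fix a position $(c^*,i^*)\in[r]\times[B]$ in its trace. Given an input $X$, elements $\tau_1,\dots,\tau_r\in\K^*$ and vectors $\rho_1,\dots,\rho_h\in\F_2^m$, define for $c=1,\dots,r$
\begin{equation}\label{eq:rec}
\sigma_c=W\rho_c,\qquad
\rho_{c+h}=M_{\tau_c}^{-1}\big(\rho_c+E\,U_c(X,\sigma_1,\dots,\sigma_{c-1})\big).
\end{equation}
Finally, put
\begin{equation}\label{eq:phi}
\Phi=\sigma_{c^*,i^*}\cdot\prod_{c=r+1}^{r+h}\ \prod_{i=1}^m(1+\rho_{c,i}).
\end{equation}
Define the \emph{level} of an index by $\lev(c)=\lceil c/h\rceil$. There are $h+1$ levels, and $\rho_{c+h}$ is computed from vectors of strictly smaller level.

\begin{rem}
In \eqref{eq:rec} the vectors $\sigma_c$ lie in $\K^B$ and the vectors $\rho_c$ lie in $\K^m$. They need not be Boolean. All three matrices act on them as matrices over $\K$. The identification of $\F_2^m$ with $\K^v$ is used only for Boolean vectors.
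\end{rem}

\begin{thm}[The recycling theorem]\label{thm:identity}
Suppose that $(1+hm)\,2^{\mu h}\le2^a$. Then for every $X\in\{0,1\}^n$, with trace $x_1,\dots,x_r$,
\begin{equation}\label{eq:identity}
x_{c^*,i^*}=\sum_{\tau_1,\dots,\tau_r\in\K^*}\ \sum_{\rho_1,\dots,\rho_h\in\F_2^m}\Phi .
\end{equation}
\end{thm}
\begin{proof}
Fix $X$. For $0\le k\le r$ we define a hybrid sum $H_k$, in which the first $k$ blocks have their true values. Set $\sigma_c=x_c$ for $c\le k$. Given $\rho_{k+1},\dots,\rho_{k+h}\in\F_2^m$ and $\tau_{k+1},\dots,\tau_r\in\K^*$, apply \eqref{eq:rec} for $c=k+1,\dots,r$ and evaluate \eqref{eq:phi}. Let $H_k$ be the sum of the results over all these choices.

The right side of \eqref{eq:identity} is $H_0$. In $H_r$ the vectors $\rho_{r+1},\dots,\rho_{r+h}$ are Boolean, so the double product in \eqref{eq:phi} is $1$ if they are all zero and $0$ otherwise. Thus $H_r=x_{c^*,i^*}$. It remains to prove that $H_{k-1}=H_k$ for every $k\in[r]$.

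Fix the summation variables that the two hybrids share, namely $\rho_{k+1},\dots,\rho_{k+h-1}$ and $\tau_{k+1},\dots,\tau_r$. For $\sigma\in\K^B$ and $u\in\F_2^m$, let $G(\sigma,u)$ be the value of \eqref{eq:phi} obtained by setting
\[
\sigma_c=x_c\ \ (c<k),\qquad \sigma_k=\sigma,\qquad \rho_{k+h}=u,
\]
and applying \eqref{eq:rec} for $c=k+1,\dots,r$. The contribution of the fixed variables to $H_k$ is $\sum_uG(x_k,u)$. In $H_{k-1}$ the map $U_k$ is evaluated on the true blocks $x_1,\dots,x_{k-1}$, so it returns $x_k$. The contribution to $H_{k-1}$ is therefore
\[
\sum_{\tau_k\in\K^*}\ \sum_{\rho_k\in\F_2^m}G\big(W\rho_k,\;M_{\tau_k}^{-1}(\rho_k+Ex_k)\big).
\]
By Lemma~\ref{lem:recycle}, the two contributions agree if $G(\cdot,u)$ has degree at most $2^a$.

Fix $u$ and put $\delta=2^\mu$. We claim that every vector $\sigma_c$ or $\rho_c$ occurring in the definition of $G$ has coordinates of degree at most $\delta^{\lev(c)-1}$ in $\sigma$. The vectors $\sigma_1,\dots,\sigma_{k-1}$ and $\rho_{k+1},\dots,\rho_{k+h}$ are constant, and $\sigma_k$ has degree one. For $c>k$ we have $\deg\sigma_c\le\deg\rho_c$. By Fact~\ref{f:arith} and induction,
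\[
\deg\rho_{c+h}\le\max\Big\{\deg\rho_c,\ \delta\cdot\max_{c'<c}\deg\sigma_{c'}\Big\}\le\delta^{\lev(c)}=\delta^{\lev(c+h)-1}.
\]
This proves the claim. Now \eqref{eq:phi} is a product of $1+hm$ factors of degree at most $\delta^h$, so its degree is at most $(1+hm)2^{\mu h}\le2^a$.
\end{proof}

\begin{thm}\label{thm:system}
Let $r,b,\alpha,\mu$ be positive integers with $r,b\le2^\mu$, and put $h=\lceil\sqrt r\,\rceil$. In an $(r,b)$-system of type $(\alpha,\mu)$, every bit of the trace is a function of $X$ of depth
\[
O\big(h(b+\alpha)+h^3\mu+h\mu\log(2h\mu)\big).
\]
\end{thm}
\begin{proof}
Take $a=9h\mu$ and $v=\lceil b/a\rceil$, so that $b\le B\le b+a\le2ab$. Pad each block with zeros to length $B$, and append zero blocks until there are $h^2$ of them. Since $h,b\le2^\mu$ and $a\ge9$,
\[
(1+hm)2^{\mu h}\le5hab\cdot2^{\mu h}\le5a\cdot2^{3h\mu}=5a\cdot2^{a/3}\le2^a .
\]
So Theorem~\ref{thm:identity} applies. Let $e=2a$ be the number of bits in an element of $\K$, and note that $e\le m$.

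Fix one term of the sum \eqref{eq:identity}. Then all the $\tau_c$ and the vectors $\rho_1,\dots,\rho_h$ are constants. Multiplying a vector by one of the constant matrices takes Boolean depth $O(\log m)$. Evaluating $U_c$ over $\K$ takes depth $O(\alpha+\mu\log e)$, by Fact~\ref{f:arith}. By induction on the level, all bits of all vectors in \eqref{eq:rec} have depth
\[
O\big(h(\alpha+\mu\log e+\log m)\big).
\]
A balanced tree of multiplications for \eqref{eq:phi} adds depth $O(\log(hm)\log e)=O(hm)$.

The sum \eqref{eq:identity} lies in $\F_2$, and our basis begins with $1$. The sum therefore equals the parity of the first bits of its terms. There are at most $2^{h^2e+hm}$ terms, so a balanced tree of $\oplus$ gates adds depth $O(h^2e+hm)$. Substituting $e=18h\mu$ and $m=O(b+h\mu)$ gives the bound.
\end{proof}

\section{A Composition Theorem for Arbitrary Functions}\label{s:comp}
To use Theorem~\ref{thm:system}, we merge $b$ consecutive steps into one block. Substituting the steps into each other would make the degree exponential in $b$. Summing over the possible values of the block keeps it small.

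\begin{lem}\label{lem:block}
Let $f_1,\dots,f_s$ be as in Definition~\ref{def:seq}, each of depth at most $d$, and let $b\ge1$. There is a $(\lceil s/b\rceil,b)$-system of type $\big(O(b+d),\,d+\lceil\log b\rceil+1\big)$ whose trace is $z_1,\dots,z_s$, followed by zeros.
\end{lem}
\begin{proof}
Append constant zero functions so that $b$ divides $s$. Let $g_{c,k}$ be the $(3d+1,d)$-formula for $f_{(c-1)b+k}$ given by Fact~\ref{f:arith}. Define the $i$-th coordinate of $U_c$ to be
\begin{equation}\label{eq:block}
\sum_{p\in\{0,1\}^b}p_i\cdot\prod_{k=1}^b\Big(1+p_k+g_{c,k}(X,x_1,\dots,x_{c-1},p_1,\dots,p_{k-1})\Big).
\end{equation}
Suppose that $x_1,\dots,x_{c-1}$ are the true blocks. If $p$ is the true $c$-th block, every factor of the product over $k$ is $1$. Otherwise, the factor at the first wrong position of $p$ is $0$. So \eqref{eq:block} has the correct value. Balanced trees for the sum and the product give the stated type.
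\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:comp}]
We may assume that $d$ is an integer and that $s$ is large. Put
\[
\mu=d+\lceil\log s\rceil+1,\qquad b=\big\lceil\sqrt{s\mu}\,\big\rceil,\qquad r=\lceil s/b\rceil .
\]
Then $\mu=O(s/\log^2s)$. Hence $\mu\le b\le s$ and $r,b\le2^\mu$. Lemma~\ref{lem:block} gives an $(r,b)$-system of type $(O(b),\mu)$, and $h=\lceil\sqrt r\,\rceil=O((s/\mu)^{1/4})$. In Theorem~\ref{thm:system}, both $hb$ and $h^3\mu$ are $O(s^{3/4}\mu^{1/4})$. The remaining term is $O(h\mu\log s)=O(hb)$, because $\mu\log s=O(\sqrt{s\mu})$.
\end{proof}

\begin{cor}\label{cor:gates}
Each of the following functions has depth $O(s^{3/4}\log^{1/4}s)$.
\begin{enumerate}
\item A function of $s^{O(1)}$ variables computed by a circuit with $s$ gates of unbounded fan-in, where each gate is a symmetric function or a threshold function with arbitrary real weights.
\item A function of $s^{O(1)}$ variables computed with $s$ binary $\wedge$ gates and any number of $\oplus$ and $\neg$ gates.
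\item Membership of a fixed vertex in the lexicographically first maximal independent set of an $s$-vertex graph, as a function of the adjacency matrix.
\end{enumerate}
\end{cor}
\begin{proof}
In each case we have a sequential composition of at most $s+1$ functions of depth $O(\log s)$. For the first item, a threshold function of $N$ variables has integer weights of $O(N\log N)$ bits \cite{Mur71}, and iterated addition has logarithmic depth. The latter fact also handles symmetric functions. For the second item, each $\wedge$ gate multiplies two affine forms in the input and the earlier $\wedge$ gates, and the output is one more affine form. For the third, $z_c=\bigwedge_{i<c}\neg(X_{i,c}\wedge z_i)$.
\end{proof}

When the steps already output long blocks, the saving is quadratic in the number of steps.

\begin{cor}\label{cor:tables}
Let $r\ge2$ and $b\ge r\log r$. Suppose that every output bit of every map in an $(r,b)$-system is computed by a decision tree of depth $b$. Then every bit of the trace has depth $O(\sqrt r\cdot b)$.
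\end{cor}
\begin{proof}
Write each decision tree as the sum, over its accepting paths, of the product of the literals on the path. The system then has type $(O(b),\mu)$ with $\mu=\lceil\log(rb)\rceil=O(\log b)$. The hypothesis gives $r\mu=O(b)$, and also $\mu\log(2h\mu)=O(\log^2b)=O(b)$. Apply Theorem~\ref{thm:system}.
\end{proof}

This includes any acyclic network of $r$ random functions from $\{0,1\}^b$ to $\{0,1\}^b$. Each of them alone needs depth $b-o(b)$ with high probability, by counting.

\section{A Parallel Simulation of Random-Access Machines}\label{s:sim}
We first express a RAM computation as a sequential composition. We then check that an alternating machine can find its way through the resulting formula. A node of a formula is named by its \emph{path}, the sequence of left and right turns that leads to it from the root. Its \emph{label} is its gate type, literal or constant.

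\begin{lem}\label{lem:ram}
The output of a word RAM running in time $t$ on $n$-bit inputs is the sequential composition of $s=\Theta(tw)$ functions $f_c$. These functions have De Morgan formulas of depth $\polylog t$, in which the label of a node can be computed from $n$, $c$ and the path in time $\polylog t$.
\end{lem}
\begin{proof}
Assume that the machine idles after halting. Let $S_i$ be its program counter and registers after $i$ steps. This string has $\Theta(w)$ bits, and $S_0$ is a constant. Note that $S_i$ determines the next instruction, and for a store it determines both the address and the value. Let $z_1,\dots,z_s$ list the bits of $S_0,\dots,S_t$, followed by the output bit, which is a function of $S_t$.

The following alternating procedure computes a bit of $S_{i+1}$, given random access to $X$ and $S_0,\dots,S_i$. It first reads $S_i$. Unless the next instruction is a load, it computes $S_{i+1}$ directly, reading one bit of $X$ if necessary. For a load from address $A$, it existentially guesses the largest $j<i$ such that $S_j$ specifies a store to $A$, or guesses $j=-1$ if there is none. If $j\ge0$, it reads $S_j$ and checks that it specifies such a store. It universally checks that no $S_{j'}$ with $j<j'<i$ does. The loaded word is the value specified by $S_j$, or zero if $j=-1$. The procedure accepts if all checks pass and the requested bit of $S_{i+1}$ is $1$.

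This takes time $\polylog t$. Turn the computation tree into a formula by using $\vee$ for existential steps and $\wedge$ for universal steps. A query to a bit $z$ becomes $(z\wedge G_1)\vee(\neg z\wedge G_0)$, where $G_0$ and $G_1$ are the two continuations. The label at a path is found by simulating the procedure along that path.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ram}]
For all large $n$, Theorem~\ref{thm:comp} applies to the composition in Lemma~\ref{lem:ram}. It yields a formula $\mathcal F$ of depth $\tO(t^{3/4})$, with parameters
\[
\mu=\polylog t,\qquad b=\tO(t^{1/2}),\qquad h,e=\tO(t^{1/4}).
\]
We keep the $\oplus$ gates of $\mathcal F$ and do not simplify constants. We index the top sum by all bit strings for $\tau_1,\dots,\tau_{h^2},\rho_1,\dots,\rho_h$. Each term is multiplied by a constant leaf that says whether all the $\tau_c$ are nonzero, and we read $M_0^{-1}$ as the identity. With these conventions, the summation indices and the field constants affect only the labels of leaves.

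\emph{The field constants.} Represent $\K$ in the power basis modulo the lexicographically first irreducible polynomial of degree $e$. Let $\theta$ be the first element of multiplicative order $2^a-1$. Both can be found by exhaustive search in space $O(e)$, and field arithmetic takes space $O(e)$. Each $\xi_k$ of Lemma~\ref{lem:pack} can be found in the same space, by searching for the element that satisfies $\xi^{2^a}=\xi$ and the $a$ conditions on $T(\beta_i\xi)$. Thus any structure constant, and any bit of an entry of $E$, $W$ or $M_\tau^{-1}$, is computable in space $O(e)$ from its indices and $\tau$. These data have $O(e+\log t)=O(e)$ bits. By Fact~\ref{f:cks}, a claimed value of such a bit can be checked in alternating time $O(e^2)=\tO(t^{1/2})$.

\emph{The labels.} We claim that a proposed label for the node at a path $\pi$ can be checked in alternating time $\tO(t^{3/4})$. Read $\pi$ from left to right. Its initial segment spells out the $\tau_c$ and $\rho_1,\dots,\rho_h$. The path then passes through the product \eqref{eq:phi} and descends through the levels of \eqref{eq:rec}. In each level it meets $O(1)$ matrix-vector products and at most one polynomial \eqref{eq:block}. Its position within a level is described by
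\begin{itemize}
\item $O(1)$ indices of $O(\log t)$ bits,
\item the summation index $p\in\{0,1\}^b$ of \eqref{eq:block}, which is a substring of $\pi$, and
\item a position in a formula of depth $\polylog t$ whose shape is fixed or is given by Lemma~\ref{lem:ram} and Fact~\ref{f:arith}.
\end{itemize}
We copy the current $p$ to a separate tape, and update the other data in time $\polylog t$ per bit of $\pi$. The total time is $\tO(t^{3/4})$. At the end we know the label, unless the node is a constant leaf. The value of such a leaf is a fixed constant, a bit of a summation index, the test that all $\tau_c$ are nonzero, or a bit of a field constant. One more scan of the tapes retrieves what is needed, and the previous paragraph handles the last case. This proves the claim.

\emph{The evaluation.} We now follow Ruzzo \cite{Ruz81}. The alternating machine finds $n$ by binary search and computes the parameters. It maintains a path and a claimed value for the node at that path, starting with the root and the value $1$. At each node it guesses the label. If the label is a gate, it also guesses values for the two children that are consistent with the claim. It then universally either checks the label and halts, or moves to one of the children. At a leaf it checks the label and the claimed value, reading at most one input bit. Moving to a child takes constant time, and each branch checks at most one label. So the machine accepts exactly when $\mathcal F(X)=1$, and it runs in time $\tO(t^{3/4})$.
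\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:qbf}]
Suppose that such a RAM exists. We may assume that $\epsilon$ is rational and less than $1/3$. Let $L\in\ATIME[n^2]$. Give every step of an alternating machine for $L$ one existential and one universal choice bit, of which it uses the one that matches its state. Then, for some $N=O(n^2)$ and some deterministic linear-time machine $V$,
\[
X\in L\iff\exists y_1\forall y_1'\cdots\exists y_N\forall y_N'\ \big[V\text{ accepts }(X,y,y')\big].
\]
Fact~\ref{f:cook} turns the right side into a quantified Boolean formula in time $\tO(n^2)$. Hence a word RAM decides $L$ in time $\tO(n^{8/3-2\epsilon})$. By Theorem~\ref{thm:ram}, $L$ is decidable in alternating time $\tO(n^{2-3\epsilon/2})$. So $\ATIME[n^2]\subseteq\ATIME[n^{2-\epsilon}]$, contradicting Fact~\ref{f:hier}.
\end{proof}

\section{Conclusion and Discussion}\label{s:disc}
A composition of $s$ shallow functions never needs depth close to $s$, however the functions are chosen and wired. The same holds for the Karchmer--Wigderson game: the players can find a differing input bit while exchanging polynomially fewer bits than there are intermediate values.

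This leaves the KRW conjecture untouched. A block composition of $k$ layers of $n$-bit functions has about $n^{k-1}$ intermediate values, while its obvious depth is only about $kn$. With two layers and $m$ inner copies, the outer function may itself have depth close to $m$, which is outside the range of Theorem~\ref{thm:comp}. Our saving appears when the number of intermediate values is not much larger than the obvious depth and each step is much shallower than that. In particular, the composition of two multiplexors, posed in \cite{Wu23}, is not resolved here.

The main question left open is the right exponent. A bound of $\tO(\sqrt s)$ would contain the space simulation of \cite{Wil25} up to logarithmic factors, and we have not reached it. No choice of parameters makes \eqref{eq:costs} smaller than $s^{3/4}$, since the product of its last two terms with the square of the first is $(rb)^3=s^3$. The loss comes from giving every block its own element $\tau_c$. If these elements cost only $\polylog s$ bits each on average, the exponent would drop to $2/3$. If all of them together cost $\tO(r/h)$ bits, it would drop to $1/2$.

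\begin{thebibliography}{BCKLS14}

\bibitem[BF90]{BF90} D. Beaver and J. Feigenbaum. Hiding instances in multioracle queries. In \emph{STACS}, 1990.

\bibitem[BCKLS14]{BCKLS14} H. Buhrman, R. Cleve, M. Kouck\'y, B. Loff and F. Speelman. Computing with a full memory: catalytic space. In \emph{STOC}, 2014.

\bibitem[CKS81]{CKS81} A. K. Chandra, D. C. Kozen and L. J. Stockmeyer. Alternation. \emph{J. ACM}, 28(1), 1981.

\bibitem[CKMS26]{CKMS26} N. Chukhin, A. S. Kulikov, I. Mihajlin and A. V. Smal. Solving one of many instances is almost as hard as solving one. arXiv:2611.36230.

\bibitem[CM24]{CM24} J. Cook and I. Mertz. Tree evaluation is in space $O(\log n\cdot\log\log n)$. In \emph{STOC}, 2024.

\bibitem[DT85]{DT85} P. W. Dymond and M. Tompa. Speedups of deterministic machines by synchronous parallel machines. \emph{J. Comput. Syst. Sci.}, 30(2), 1985.

\bibitem[FS26]{FS26} M. Folkertsma and F. Speelman. Shallow quantum circuits are deeper than you think. arXiv:2612.02413.

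\bibitem[HLMW86]{HLMW86} J. Y. Halpern, M. C. Loui, A. R. Meyer and D. Weise. On time versus space III. \emph{Math. Systems Theory}, 19(1), 1986.

\bibitem[H\aa s98]{Has98} J. H\aa stad. The shrinkage exponent of De Morgan formulas is 2. \emph{SIAM J. Comput.}, 27(1), 1998.

\bibitem[HPV77]{HPV77} J. Hopcroft, W. Paul and L. Valiant. On time versus space. \emph{J. ACM}, 24(2), 1977.

\bibitem[KK26]{KK26} A. Karchmer and M. Karchmer. A counterexample to a strong form of the KRW conjecture. arXiv:2612.41222.

\bibitem[KRW95]{KRW95} M. Karchmer, R. Raz and A. Wigderson. Super-logarithmic depth lower bounds via the direct sum in communication complexity. \emph{Comput. Complexity}, 5(3/4), 1995.

\bibitem[KW90]{KW90} M. Karchmer and A. Wigderson. Monotone circuits for connectivity require super-logarithmic depth. \emph{SIAM J. Discrete Math.}, 3(2), 1990.

\bibitem[Mak97]{Mak97} L. Mak. Parallelism always helps. \emph{SIAM J. Comput.}, 26(1), 1997.

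\bibitem[Mei23]{Meir23} O. Meir. Toward better depth lower bounds: a KRW-like theorem for strong composition. In \emph{FOCS}, 2023. arXiv:2306.00615.

\bibitem[MS21]{MS21} I. Mihajlin and A. Smal. Toward better depth lower bounds: the XOR-KRW conjecture. In \emph{CCC}, 2021.

\bibitem[Mur71]{Mur71} S. Muroga. \emph{Threshold Logic and Its Applications}. Wiley, 1971.

\bibitem[PV76]{PV76} M. S. Paterson and L. G. Valiant. Circuit size is nonlinear in depth. \emph{Theoret. Comput. Sci.}, 2(3), 1976.

\bibitem[PPR80]{PPR80} W. J. Paul, E. J. Prau\ss\ and R. Reischuk. On alternation. \emph{Acta Informatica}, 14, 1980.

\bibitem[PR81]{PR81} W. J. Paul and R. Reischuk. On time versus space II. \emph{J. Comput. Syst. Sci.}, 22(3), 1981.

\bibitem[PF79]{PF79} N. Pippenger and M. J. Fischer. Relations among complexity measures. \emph{J. ACM}, 26(2), 1979.

\bibitem[Ruz81]{Ruz81} W. L. Ruzzo. On uniform circuit complexity. \emph{J. Comput. Syst. Sci.}, 22(3), 1981.

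\bibitem[Sch78]{Sch78} C.-P. Schnorr. Satisfiability is quasilinear complete in NQL. \emph{J. ACM}, 25(1), 1978.

\bibitem[Wil25]{Wil25} R. Williams. Simulating time with square-root space. In \emph{STOC}, 2025. arXiv:2502.17779.

\bibitem[Wu23]{Wu23} H. Wu. An improved composition theorem of a universal relation and most functions via effective restriction. arXiv preprint, October 2023.

\end{thebibliography}
\end{document}
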